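\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}

\def\C{\mathbb C}
\def\P{\mathbb P}
\def\dbar{\bar\partial}
\def\Ok{\mathcal O}
\def\A{\mathcal A}
\def\Sw{\mathcal S}
\def\Hs{\mathcal H}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\N{\mathcal N}
\def\p{\mathfrak p}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Currents and ideals of differential operators]{Currents with prescribed annihilator ideals of differential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{32A27, 32C38, 35N10}
\keywords{residue currents, division of distributions, holonomic modules, Hermitian duality}

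\begin{abstract}
We show that any algebraic family of holonomic ideals in the Weyl algebra, over an arbitrarily singular parameter variety, is the annihilator of a tempered current, and that the corresponding inhomogeneous systems are solvable in tempered distributions. The main step is a uniform form of Kashiwara's Hermitian duality: a flat polynomial connection of size $\lambda$ has a full set of non-holomorphic solutions which grow polynomially in $\lambda$ and in the variables, with an exponent depending only on the dimension, rank and degree. As an application, the Ehrenpreis--Malgrange solvability theorem holds for holomorphic quantum integrable systems with polynomial coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Let $h\neq0$ be a polynomial on $\C^m$. The ideal generated by $h$ is the annihilator of the residue current $\dbar(1/h)$, and every tempered distribution can be divided by $h$. There is a similar elementary fact for the Weyl algebra $A_n=\C\langle z_j,\partial_j\rangle$, where $\partial_j=\partial/\partial z_j$. If $f$ is a polynomial, the left ideal generated by the operators $\partial_j-\partial f/\partial z_j$ is the annihilator of $e^f$, which is not tempered in general. However, $A_n$ commutes with antiholomorphic functions, so this ideal is also the annihilator of $e^{f-\bar f}$. This function has modulus one, however large the coefficients of $f$ are.

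Both facts have been greatly generalized. The first was extended to complete intersections by Dickenstein--Sessa and Passare, \cite{DS,Pa}, to all ideals by Andersson and Wulcan, \cite{AW}, and to ideals on singular varieties by L\"ark\"ang, \cite{Lar}. The corresponding division theorem is due to Malgrange, \cite{Mal1}. The second was extended to regular holonomic systems by Kashiwara, \cite{Ka}. His conjecture that regularity is not needed was proved through the work of Sabbah and Mochizuki, \cite{Sa1,Mo1,Sa2}.

These results are the two extreme cases of one problem, in which a holonomic system varies over a parameter variety. The closest earlier work that we know of is by Monteiro Fernandes and Sabbah, \cite{MS}. They treat analytic families of \emph{regular} systems with a fixed singular locus, locally over a smooth curve. In general the singularities are irregular, they move and collide, and the coefficients become unbounded. One then needs estimates which are uniform in the family, and these are not provided by the theory for a single system.

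In this article we solve the problem for all algebraic families. Let $\A=A_n[w_1,\dots,w_m]$, acting on the space $\Sw'=\Sw'(\C^n_z\times\C^m_w)$ of tempered distributions on the underlying real vector space. A finitely generated left $\A$-module $M$ is \emph{fibrewise holonomic} if $M/\sum(w_i-c_i)M$ is a holonomic $A_n$-module, possibly zero, for every $c\in\C^m$.

\begin{thm}\label{thmmain}
Let $M$ be fibrewise holonomic. Then
\[
\Ext^j_\A(M,\Sw')=0\quad\text{for all } j\geq1,
\]
and $M$ embeds in $(\Sw')^q$ for some $q$. In particular, if $\mathcal J\subseteq\A$ is a left ideal and $\A/\mathcal J$ is fibrewise holonomic, then there is a vector-valued tempered current $R$ with $\ann_\A R=\mathcal J$.
\end{thm}

If $M$ is presented by a matrix $P$, the case $j=1$ says that $Pu=v$ has a tempered solution whenever $v$ is tempered and $Qv=0$ for all rows $Q$ with $QP=0$. No regularity or flatness is assumed. Since $\mathcal J$ may contain any ideal of $\C[w]$, the parameter variety may be singular, non-reduced and of mixed dimension.

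The analytic content is the following substitute for $e^{f-\bar f}$. Let $L=\sum L_jdz_j$, where the $L_j$ are $r\times r$ matrices of polynomials in $z$ of degree at most $d$. We say that $L$ is \emph{flat} if $\partial L=L\wedge L$, and has \emph{size} $\lambda\geq2$ if all its coefficients have modulus at most $\lambda$.

\begin{thm}\label{thmuniform}
There is a constant $C=C(n,r,d)$ such that for every flat $L$ of size $\lambda$, there are smooth matrices $U$ and $V$ on $\C^n$, of formats $r\times q$ and $q\times r$ with $q\leq C$, which satisfy
\begin{equation}\label{eqpair}
\partial U=LU,\qquad \partial V=-VL,\qquad UV=I
\end{equation}
and $|U(z)|+|V(z)|\leq(\lambda+|z|)^C$.
\end{thm}

Holomorphic solutions can be as large as $\exp(c\lambda|z|^{d+1})$. For a fixed $L$, solutions of \emph{some} polynomial growth exist by the theorem of Sabbah and Mochizuki. What is new is that the exponent is independent of $L$, and that the dependence on $\lambda$ is polynomial. We use their theorem, as well as Malgrange's, in the proofs.

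We also obtain two results on non-holonomic systems. The space $\Sw'(\C^n)$ is an injective module over every completely integrable commutative subalgebra of $A_n$, see Theorem~\ref{thmintegrable}. For $n\leq2$, the space $\Sw'$ is injective over all of $\A$, see Theorem~\ref{thmtwo}.

\subsection{Rank one systems over a hypersurface}

The following special case shows how the two elementary facts combine.

\begin{prop}
Let $f(z,w)$ and $h(w)\neq0$ be polynomials. The annihilator in $\A$ of $R=e^{f-\bar f}\,\dbar(1/h)$ is generated by $h$ and the operators $\partial_j-\partial f/\partial z_j$.
\end{prop}

\begin{proof}
Conjugation by $e^{f-\bar f}$ preserves $\A$ and reduces us to $f=0$. An operator $\sum Q_j\partial_j+p(z,w)$ then sends $R$ to $p\,\dbar(1/h)$, which vanishes exactly when $h$ divides $p$.
\end{proof}

In higher rank there is no such formula, and most of the article is devoted to Theorem~\ref{thmuniform}. After the preliminaries in Section~\ref{sectprel}, we prove it for $n=1$ in Section~\ref{sectone}, by an $L^2$-identity. For $n\geq2$, the solutions of polynomial growth define a sheaf on projective space. The one-variable case controls this sheaf along lines, but it does not bound its second Chern class. That bound comes from a rigidity argument in Section~\ref{sectchern}, and Theorem~\ref{thmuniform} is proved in Section~\ref{sectseveral}. We deduce Theorem~\ref{thmmain} in Section~\ref{sectmain}, and discuss non-holonomic systems in Section~\ref{sectnonhol}.

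\section{Preliminaries}\label{sectprel}

\subsection{Tempered distributions}

Let $\Hs^s$ be the Hilbert space with norm $\|\phi\|_s=\|(1+|z|^2-\Delta)^{s/2}\phi\|_{L^2(\C^n)}$. Then $\Sw(\C^n)=\bigcap\Hs^s$ and $\Sw'(\C^n)=\bigcup\Hs^s$. We use Malgrange's division theorem, \cite{Mal1}, in the following form.

\begin{thm}\label{thmmal}
$\Sw'(\mathbb R^N)$ is an injective module over $\C[x_1,\dots,x_N]$.
\end{thm}

Since $\C[z,\bar z,w,\bar w]$ is free over $\C[w]$, it follows that $\Sw'$ is injective over $\C[w]$. By Fourier transformation, the $\partial$- and $\dbar$-complexes of tempered distributions, in any subset of the variables, are exact in positive degrees.

By Baire's theorem, $\partial$ therefore has a bounded linear right inverse from the closed $(j,0)$-forms in $\Hs^{-s}$, $j\geq1$, to some $\Hs^{-s'}$. Call these right inverses $\sigma$. On $(j+1,0)$-forms in $\Hs^{-s-1}$, let $G$ be orthogonal projection to the closed forms followed by $\sigma$. On $(j,0)$-forms, let $G=\sigma(1-G\partial)$. These operators are bounded into some $\Hs^{-s'}$, and
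\begin{equation}\label{eqhomotopy}
\partial G+G\partial=1\quad\text{on $(j,0)$-forms in }\Hs^{-s}.
\end{equation}

\subsection{Holonomic modules}

We refer to \cite{Bj} for the Weyl algebra $A_n(K)$ over a field $K$ of characteristic zero. A finitely generated module is holonomic if its graded module, for a good filtration by total degree, has support of dimension at most $n$.

\begin{lma}\label{lmaserre}
Subquotients of a fibrewise holonomic module are fibrewise holonomic. If $M$ is fibrewise holonomic and killed by a prime $\p\subset\C[w]$, and $K$ is the fraction field of $\C[w]/\p$, then $M\otimes K$ is holonomic over $A_n(K)$.
\end{lma}

\begin{proof}
The case of quotients is clear. Let $M'\subseteq M$, and let $\mathfrak m\subset\C[w]$ be maximal. As $\mathfrak m$ is central, the Artin--Rees lemma shows that $M'/\mathfrak mM'$ is a subquotient of some $M/\mathfrak m^kM$, which is holonomic. Finally, by generic freeness of the graded module, $M\otimes K$ has the same Hilbert function as the fibre of $M$ at a general point of $Z(\p)$.
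\end{proof}

The following is the solution of Kashiwara's conjecture, see \cite[\S II.3]{Sa1}, \cite[\S4.4]{Mo1} and \cite[\S12.6]{Sa2}.

\begin{thm}\label{thmksm}
Let $\mathcal M$ be a holonomic $\mathcal D_X$-module on a complex manifold $X$. The sheaf of $\mathcal D_X$-homomorphisms from $\mathcal M$ to the sheaf of distributions is a holonomic $\mathcal D$-module on the conjugate manifold $\bar X$.
\end{thm}

\subsection{Sheaves on projective space}

The first part below is the Grauert--M\"ulich theorem, \cite[Theorem~3.1.2]{HL}. The second is due to Maruyama, \cite{Mar}; see also \cite[Theorem~4.4]{Lan}.

\begin{thm}\label{thmsheaves}
\textup{(a)} A slope semistable torsion-free sheaf of rank $r$ and slope $\mu$ on $\P^n$ splits on a general line as $\bigoplus\Ok(k_i)$ with $|k_i-\mu|\leq r$.

\textup{(b)} For $n\geq 2$, the reflexive sheaves of rank $r$ on $\P^n$ for which $|c_1|$, $c_2$ and the maximal slope are bounded above by given constants form a bounded family. In particular, a fixed twist makes all of them globally generated.
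\end{thm}

\subsection{Solutions of flat connections}

Until the end of Section~\ref{sectseveral}, $C$ denotes positive integers which depend only on $n,r,d$, and may change from line to line. Constants implied by $O(\cdot)$ need not be uniform. A function is \emph{controlled} if it is bounded by $(\lambda+|z|)^C$.

A \emph{solution} is a column $u$ with $\partial u=Lu$, and a \emph{dual solution} is a row $v$ with $\partial v=-vL$. Both classes are preserved by $\bar z_j$ and $\dbar_j=\partial/\partial\bar z_j$, and $vu$ is antiholomorphic. We call $(U,V)$ a \emph{pair} if it satisfies \eqref{eqpair}.

On the ball of radius $(\lambda+|z|)^{-C}$ around $z$, the holomorphic fundamental matrix $\Phi$ with $\Phi(z)=I$ and its inverse have norm at most $2$. If $u$ is a distribution solution, then $\Phi^{-1}u$ is antiholomorphic. Cauchy's estimates and the mean value property thus give
\begin{equation}\label{eqcauchy}
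\begin{split}
|\partial^\alpha\dbar^\beta u(z)|&\leq(\lambda+|z|)^{C_{\alpha,\beta}}\sup_{|z'-z|\leq1}|u(z')|,\\
|u(z)|&\leq(\lambda+|z|)^{C_s}\|u\|_{-s},
\end{split}
\end{equation}
with exponents independent of $L$. The same holds for dual solutions.

\begin{lma}\label{lmapair}
Let $W$ be an $r\times r$ matrix of solutions of polynomial growth, with $\det W\not\equiv0$. Then there is a pair of polynomial growth. If $W$ is controlled and equals $I$ at a point of norm at most $C$, then there is a controlled pair with $q\leq C$.
\end{lma}

\begin{proof}
Write $\tr L=\partial f$ with $f$ a polynomial. Then $p=e^{\bar f-f}\det W$ is antiholomorphic of polynomial growth, hence a polynomial in $\bar z$. The matrix $W'=e^{\bar f-f}\operatorname{adj}W$ equals $pW^{-1}$ on a dense set. So its rows are dual solutions, and $WW'=pI$. Let $c$ be the largest coefficient of $p$, say that of $\bar z^\beta$. By Taylor's formula,
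\[
cI=\sum_{|\alpha|\leq\deg p}\frac{(-\bar z)^\alpha}{\alpha!\,\beta!}\,\dbar^{\alpha+\beta}(WW').
\]
Leibniz' rule now writes $I$ as a finite sum of products of solutions and dual solutions, which gives a pair. Its growth is bounded by \eqref{eqcauchy}. In the controlled case, $\deg p\leq C$ and $|c|\geq1/C$, so the last statement follows.
\end{proof}

\begin{lma}\label{lmaexist}
Every flat $L$ has a pair of polynomial growth.
\end{lma}

\begin{proof}
The system $\partial u=Lu$ is an algebraic holonomic module on $\C^n$. Apply Theorem~\ref{thmksm} to the analytification of its direct image on $\P^n$. We get a holonomic module on the conjugate of $\P^n$, which over $\C^n$ is the sheaf of solutions. It has a global good filtration by \cite{Mal2}. Hence it has a coherent subsheaf with the same stalk at $0$, and this subsheaf becomes globally generated after twisting by a multiple of the hyperplane at infinity. Near infinity, its sections are then distributions divided by a power of a local equation of this hyperplane, so they are tempered solutions on $\C^n$. They have polynomial growth by \eqref{eqcauchy}, and their values at $0$ span $\C^r$. Lemma~\ref{lmapair} applies.
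\end{proof}

\section{The case of one variable}\label{sectone}

We start from the identity $\|P\phi\|_0=\|P^*\phi\|_0$, which H\"ormander used for operators with constant coefficients in \cite{Ho}.

\begin{lma}\label{lmascalar}
Let $P=\sum c_{\alpha\beta}z^\alpha\partial^\beta\in A_n$ have total degree at most $k$, with $\max|c_{\alpha\beta}|=1$. For $v\in\Hs^{-s}$, the equation $Pu=v$ has a solution with $\|u\|_{-s'}\leq c\|v\|_{-s}$, where $s'$ and $c$ depend only on $n,k,s$.
\end{lma}

\begin{proof}
By the Hahn--Banach theorem, it suffices to prove $\|\phi\|_s\leq c\|P\phi\|_{s'}$ for $\phi\in\Sw$ and all such $P$, and to apply this to the transpose.

The adjoint $P^*$ lies in the algebra $\bar A_n$ generated by the $\bar z_j$ and $\dbar_j$, which commutes with $A_n$. Thus $PP^*=P^*P$, and for $Q\in\bar A_n$,
\[
\|P^*Q\phi\|_0=\|PQ\phi\|_0=\|QP\phi\|_0.
\]
Commutators with $z_j$ and $\partial_j$ differentiate the symbol of $P$. By Taylor's formula, each $c_{\alpha\beta}$ is therefore a finite sum $\sum Q_iPQ_i'$, with $Q_i,Q_i'\in A_n$ depending only on $n,k,\alpha,\beta$. Taking adjoints, we get $\|\phi\|_{-k'}\leq c\|P\phi\|_{k'}$, where $k'$ depends only on $n$ and $k$.

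We apply this to $Q\phi$, for all monomials $Q\in\bar A_n$ of degree at most $l$. Since $|z|^2-\Delta=\sum(z_j\bar z_j-4\partial_j\dbar_j)$, the norm $\|\psi\|_{t+1}$ is dominated by $\|\psi\|_t+\sum(\|\bar z_j\psi\|_t+\|\dbar_j\psi\|_t)$. Hence $\|\phi\|_{l-k'}\leq c_l\|P\phi\|_{l+k'}$.
\end{proof}

\begin{prop}\label{propone}
Theorem~\ref{thmuniform} holds for $n=1$.
\end{prop}

\begin{proof}
We identify $L$ with $L_1$ and $\partial$ with $\partial_1$. Put $B_0=I$ and $B_{k+1}=LB_k-dB_k/dz$. As operators, $(\partial-L)B_k=B_k\partial-B_{k+1}$, so $\partial^k-B_k$ is a right multiple of $\partial-L$.

For each standard basis vector $e_i$, there is a non-trivial relation $\sum_{k=0}^rB_ke_ip_k=0$ with polynomials $p_k$ of degree at most $C$. Normalize it so that $P_i=\sum\partial^kp_k$ has largest coefficient of modulus one. Then $e_iP_i=(\partial-L)Q_i$, where the column $Q_i$ has degree at most $C$ and coefficients at most $\lambda^C$. Solving $P_iu_i=\delta_0$ by Lemma~\ref{lmascalar}, we obtain a matrix $E=(Q_iu_i)$ with
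\[
(\partial-L)E=\delta_0I,\qquad \|E\|_{-C}\leq\lambda^C.
\]
Now $W=\pi\bar zE$ is a matrix of solutions, controlled by \eqref{eqcauchy}. If $\Phi(0)=I$, then $\Phi^{-1}E-I/(\pi\bar z)$ is antiholomorphic, so $W(0)=I$. We conclude by Lemma~\ref{lmapair}.
\end{proof}

\section{A bound for the second Chern class}\label{sectchern}

In this section we express $c_2$ as a residue along the polar divisor, and show that this residue is rigid. The computation is a finite-jet version of the rigidity of Chern--Simons classes of flat connections, cf.\ \cite{CS,BE}. Boundedness of algebraic connections with bounded irregularity is studied by Mochizuki in \cite{Mo2}. We need a bound for a given lattice, and prove it directly.

\begin{prop}\label{propchern}
Fix $r$ and $k$. Let $\E$ be a vector bundle of rank $r$ on $\P^2$, with a flat connection $\E\to\E\otimes\Omega^1(kH)$, where $H$ is a line. Assume that $\E|_H=\bigoplus\Ok(k_i)$ with $|k_i|\leq k$. Then $c_2(\E)$ belongs to a finite set depending only on $r$ and $k$.
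\end{prop}

\begin{proof}
Use the standard charts $\Omega_0=\P^2\setminus H$, $\Omega_1$ with coordinates $(x,y)$, and $\Omega_2$ with coordinates $(x',y')=(x/y,1/y)$, where $H=\{x=0\}$. Choose holomorphic frames on $\Omega_1$ and $\Omega_2$, with transition matrix $g$ and connection forms $A$ and $A'$. With $\theta=dg\,g^{-1}$,
\begin{equation}\label{eqgauge}
gA'g^{-1}=A+\theta,\qquad dA+A\wedge A=0.
\end{equation}
We expand forms in the basis $dx/x$, $dy/y$, and let $\Res$ be the constant Laurent coefficient of a $2$-form. It vanishes on exact forms, and on forms without a pole along one of the lines $x=0$, $y=0$, $y'=0$.

Represent the Atiyah class of $\E$ using the given connection on $\Omega_0$ and the trivial connections of the two frames. The trace of its square is the \v Cech cocycle $\pm\tr(A\wedge\theta)$. Since $\Res$ identifies $H^2(\P^2,\Omega^2)$ with $\C$, the number
\[
\rho=\Res\tr(A\wedge\theta)
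\]
is a universal non-zero multiple of $c_1^2-2c_2$. As $|c_1|\leq rk$, it remains to show that $\rho$ takes finitely many values.

We may assume that $g$ is diagonal modulo $x$, with entries $y^{k_i}$. Changing the frames successively by $\exp(x^jb(y))$ and $\exp(x'^jb'(y'))$, for $j=1,\dots,2k$, we remove all but a bounded range of powers of $y$ from the coefficient of $x^j$ in $g$. Modulo $x^{2k+1}$, both $g$ and $g^{-1}$ are then Laurent polynomials of bounded degree. The powers of $y$ are bounded below in $A$ and above in $A'$. By \eqref{eqgauge}, $A$ and $A'$ are thus Laurent polynomials of bounded degree modulo $x^{k+1}$.

These truncations define a point of an affine algebraic set $Y$ depending only on $r$ and $k$. It consists of the truncated data of these degrees such that $g$ is invertible, $A$ and $A'$ have poles of order at most $k$ in $x$ and no pole along $y=0$ and $y'=0$ respectively, and the two equations \eqref{eqgauge} hold modulo $x^{k+1}$ and modulo $x$ respectively. Then $\rho$ is a regular function on $Y$. We claim that it is constant on every holomorphic arc in $Y$, and hence on each of the finitely many components.

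Let a dot denote the derivative along the arc. Put $\xi=\dot gg^{-1}$, $B=gA'g^{-1}$, and $\omega(\alpha)=\tr(\dot\alpha\wedge\alpha)$. The error $B-A-\theta$ is divisible by $x^{k+1}$, so it does not affect the residues below, and we ignore it. The two expressions for $B$ give
\begin{align*}
\omega(B)&=\omega(A')+2\tr(\xi B\wedge B),\\
\omega(B)&=\omega(A)+\omega(\theta)+\bigl(\tr(A\wedge\theta)\bigr)^{\displaystyle\cdot}+2\tr(\dot\theta\wedge A).
\end{align*}
The forms $\omega(A')$, $\omega(A)$ and $\omega(\theta)$ have no pole along $y'=0$, $y=0$ and $x=0$ respectively. Using $\dot\theta=d\xi+[\xi,\theta]$, we get
\begin{align*}
\dot\rho/2&=\Res\bigl(\tr(\xi B\wedge B)-\tr(\dot\theta\wedge A)\bigr)\\
&=\Res\bigl(\tr(\xi(dA+A\wedge A))+\tr(\xi\theta\wedge\theta)-d\tr(\xi A)\bigr)=0.\qedhere
\end{align*}
\end{proof}

\begin{prop}\label{propbounded}
Given $n\geq2$, $r$ and $k$, there is $j$ with the following property. Let $\E$ be a reflexive sheaf of rank $r$ on $\P^n$, with a flat connection $\E\to\E\otimes\Omega^1(kH)$, where $H$ is a hyperplane. If the splitting type of $\E$ on a general line contained in $H$ lies in $[-k,k]$, then $\E(j)$ is globally generated.
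\end{prop}

\begin{proof}
The restriction of $\E$ to a general plane is a vector bundle to which Proposition~\ref{propchern} applies. So $c_1$ and $c_2$ are bounded. By semicontinuity, the splitting type on a general line of $\P^n$ is at most $k$, which bounds the maximal slope. Now use Theorem~\ref{thmsheaves}(b).
\end{proof}

\section{Uniform solutions in several variables}\label{sectseveral}

Let $n\geq2$, and let $L$ be flat of size $\lambda$. In this section, algebraic geometry refers to the coordinates $\bar z$, and $H\subset\P^n$ is the hyperplane at infinity.

Let $N$ be the $\C[\bar z]$-module of solutions of polynomial growth. If $(U,V)$ is a pair from Lemma~\ref{lmaexist}, then $VU$ is an idempotent polynomial matrix of rank $r$, and $u\mapsto Vu$ identifies $N$ with its image. Thus $N$ is an algebraic vector bundle of rank $r$, with the flat connection $\dbar$. For the same reason, its restriction to an affine subspace consists of the solutions of polynomial growth on that subspace.

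\subsection{Growth along lines}

The \emph{order} $\delta(u)$ is the infimum of all $s$ such that $u=O(|z|^s)$ at infinity. For $a\in H$, let $\delta_a(u)$ be the order of $u$ on the line $\ell_a$ through $0$ and $a$.

Let $\ell$ be a line $t\mapsto b+tb'$, with $|b|,|b'|\leq\rho$. The pull-back of $L$ has size $(\lambda+\rho)^C$. By Proposition~\ref{propone}, it has a pair $(U_\ell,V_\ell)$ bounded by $(\lambda+\rho+|t|)^C$. For a solution $u$ of order at most $s$ on $\ell$, we thus have
\begin{equation}\label{eqline}
u=U_\ell\,p,\quad\text{where $p=V_\ell u$ is a polynomial in $\bar t$ with }\deg p\leq s+C.
\end{equation}
Suppose that $u\in N$, and that $\delta_a(u)\leq s$ for a dense set of $a$. Estimating $p$ by its values on the unit disc, and using continuity, we get
\begin{equation}\label{eqgrowth}
|u(z)|\leq(\lambda+|z|)^C(1+|z|)^s\sup_{|z'|\leq1}|u(z')|.
\end{equation}

In the next lemma, $a\in\C^{n-1}$ stands for the direction of $(1,a)$. Both the lemma and \eqref{eqgrowth} also apply on any plane through the origin.

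\begin{lma}\label{lmainterp}
Let $u\in N$ have order at most $J\geq0$ on every line parallel to one of the $z_2,\dots,z_n$-axes. Let $\Xi=\Xi_2\times\dots\times\Xi_n\subset\C^{n-1}$, where each $\Xi_i$ has more than $J+C$ points. If $\delta_a(u)\leq s$ for all $a\in\Xi$, then $\delta_a(u)\leq s+C$ for all $a\in\C^{n-1}$.
\end{lma}

\begin{proof}
Fix $a_i\in\Xi_i$ for $i\geq3$. For large $t$, apply \eqref{eqline} to the line $\tau\mapsto(t,t\tau,ta_3,\dots,ta_n)$. For fixed $\tau$, its pair is $O(|t|^C)$. The polynomial $p$ has degree at most $J+C$, and is $O(|t|^{s+C})$ at the points of $\Xi_2$. By Lagrange interpolation, it satisfies such a bound at every fixed $\tau$, and then so does $u$. This replaces $\Xi_2$ by $\C$ and $s$ by $s+C$. Repeat for the other variables.
\end{proof}

\subsection{The sheaf defined by growth}

For a rational section $u$ of $N$, let
\[
\delta^*(u)=\inf_\Omega\,\sup_{a\in\Omega}\delta_a(u),
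\]
where $\Omega$ runs over the sufficiently small non-empty Zariski open subsets of $H$. Then $\delta^*(u+u')\leq\max(\delta^*(u),\delta^*(u'))$, and $\delta^*(pu)=\delta^*(u)+\deg p$ for rational functions $p$. By \eqref{eqgrowth},
\begin{equation}\label{eqdelta}
\delta^*(u)\leq\delta(u)\leq\delta^*(u)+C\quad\text{for }u\in N.
\end{equation}
The difference $\delta^*(u)-\deg(Vu)$ is bounded, although not uniformly in $L$. Hence $\Lambda=\{u:\delta^*(u)\leq0\}$ is a lattice over the local ring of $\P^n$ along $H$. Let $\N$ be the reflexive extension of $N$ to $\P^n$ defined by $\Lambda$, so that
\begin{equation}\label{eqsections}
H^0(\N(j))=\{u\in N:\delta^*(u)\leq j\}.
\end{equation}
By \eqref{eqcauchy}, \eqref{eqdelta} and Leibniz' rule, $\delta^*(\dbar_ju)\leq\delta^*(u)+C$. Thus the connection on $\N$ has a pole of order at most $C$ along $H$.

Let $H^\circ\subseteq H$ be the set where $\N$ is locally free. Its complement has codimension at least two in $H$. For $a\in H^\circ$, we compare two lattices at the point $a$ of $\ell_a$: the stalk $\Lambda_a$ of the restriction of $\N$, and $G_a=\{u:\delta_a(u)\leq0\}$. We write $x$ for a local equation of $H$.

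\begin{lma}\label{lmacompare}
We have $|c_1(\N)|\leq C$, and $x^CG_a\subseteq\Lambda_a\subseteq x^{-C}G_a$ for all $a\in H^\circ$.
\end{lma}

\begin{proof}
A germ of $\N$ at $a$ has the form $u/p$, where $u\in H^0(\N(j))$ and $p$ has degree exactly $j$ on $\ell_a$. So \eqref{eqdelta} gives $\Lambda_a\subseteq x^{-C_0}G_a$ for some $C_0\leq C$.

Consider the bundle on the projective line defined by $N|_{\ell_a}$ and $G_a$. By \eqref{eqline}, its twist by $-C$ has no sections, and its twist by $C$ is generically generated by the columns of $U_{\ell_a}$. Its degree thus lies in $[-C,C]$. The colength of $\Lambda_a$ in $x^{-C_0}G_a$ therefore differs from $-c_1(\N)$ by at most $C$. It follows that it is enough to bound this colength for a single $a\in H^\circ$.

We use a dimension count in the style of Siegel. Let $x=1/\bar z_1$ and $y=(\bar z_2,\dots,\bar z_n)/\bar z_1$. Choose a basis $e_1,\dots,e_r$ of $\Lambda$ in $N[1/\bar z_1]$. For integers $\kappa$ and $J$, let $E$ be the space of sums
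\[
u=\sum_{i=1}^r\sum_{l=0}^{\kappa-1}x^lp_{il}(y)e_i,
\]
where the $p_{il}$ have degree at most $J$ in each variable. A large power of $\bar z_1$ multiplies $E$ into $N$. The products have order at most $J+c_L$ on the lines of Lemma~\ref{lmainterp}, where $c_L$ is independent of $J$. Choose a grid $\Xi$ as in that lemma, with $J+c_L'$ points in each factor, and so general that the $e_i$ form a basis of $\Lambda_a$ for each $a\in\Xi\subset H^\circ$. Consider the map
\[
E\longrightarrow\bigoplus_{a\in\Xi}\Lambda_a/(\Lambda_a\cap x^\kappa G_a).
\]
If $u$ is in its kernel, Lemma~\ref{lmainterp} gives $\delta^*(u)\leq-\kappa+C_1$, with $C_1\leq C$. Then $p_{il}=0$ for $l<\kappa-C_1$. So the map has rank at least $r(\kappa-C_1)(J+1)^{n-1}$. For $J$ large, some summand on the right must have dimension at least $r(\kappa-C_1)$.

This summand has colength at most $b=r(C_0+C_1)$ in $x^{-C_0}G_a/x^\kappa G_a$. Hence $x^{b-C_0}G_a\subseteq\Lambda_a+x^\kappa G_a$. Taking $\kappa>b$, Nakayama's lemma gives $x^{b-C_0}G_a\subseteq\Lambda_a$.
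\end{proof}

To use Proposition~\ref{propbounded}, we also need information about lines contained in $H$.

\begin{lma}\label{lmathick}
There is $\kappa\leq C$ with the following property. Let $l\subset H^\circ$ be a line, let $\Pi$ be the projective plane spanned by $l$ and $0$, and let $\kappa l\subset\Pi$ be defined by $x^\kappa=0$. Then the restriction
\[
H^0(\kappa l,\N(-\kappa))\longrightarrow H^0(l,\N(-\kappa))
\]
is zero.
\end{lma}

\begin{proof}
Suppose that $\sigma$ has non-zero restriction. Choose linear coordinates $z_1,z_2$ on the affine part of $\Pi$. Let $p(\bar z_1,\bar z_2)$ be homogeneous of degree $J+\kappa$, vanishing on $J+\kappa$ distinct lines $\ell_a$, where $a\in\Xi\subset\C$. For large $J$, Serre vanishing shows that $p\sigma$ lifts to a section $u$ of $\N(J)|_\Pi$.

By Lemma~\ref{lmacompare} and \eqref{eqgrowth}, $u$ has order at most $J+C$. For $a\in\Xi$, its restriction to $\ell_a$ lies in $x^{\kappa-J}\Lambda_a$, so $\delta_a(u)\leq J-\kappa+C$. If $\kappa>C$, Lemma~\ref{lmainterp} gives such a bound for all $a\in\C$. On the other hand, Lemma~\ref{lmacompare} gives $\delta_a(u)\geq J-C$ at any $a\in l$ where $p\sigma$ does not vanish. This is impossible once $\kappa$ exceeds a constant depending only on $n,r,d$.
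\end{proof}

We now modify $\N$ along $H$, in a way reminiscent of Langton's semistable reduction, cf.\ \cite[\S2.B]{HL}.

\begin{prop}\label{propsections}
There are $u_1,\dots,u_r\in N$, linearly independent over $\C[\bar z]$, with $\delta(u_i)\leq C$.
\end{prop}

\begin{proof}
Take $\kappa$ from Lemma~\ref{lmathick}. Let $\F$ be the direct image of $\N/\N(-\kappa)$ under the projection from $0$ to $H$. It is filtered by twists of $\N|_H$, so it is torsion-free on $H$, of rank $r\kappa$. Its structure over $\Ok_{\P^n}$ is given by a map $\F\to\F(1)$, namely multiplication by the equation of $H$.

The Harder--Narasimhan filtration of $\F$ has at most $r\kappa$ slopes. We can therefore choose $b$, with $\kappa+r\kappa<b\leq C$, such that no slope lies in $[b-1,b]$. Let $\F^+$ be the part with slopes greater than $b$. Every map $\F^+\to(\F/\F^+)(1)$ vanishes, by comparison of slopes, so $\F^+$ is an $\Ok_{\P^n}$-submodule.

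By Theorem~\ref{thmsheaves}(a), $\F^+(-\kappa)$ is globally generated on a general line $l\subset H$. Lemma~\ref{lmathick} shows that the natural map $\F^+\to\N|_H$ vanishes along $l$. Since $\N|_H$ is torsion-free, the map is zero. The inverse image $\E\subseteq\N$ of $\F^+$ thus satisfies
\[
\N(-\kappa)\subseteq\E\subseteq\N(-1).
\]
In particular $|c_1(\E)|\leq C$, and the connection on $\E$ has a pole of order at most $C$. Moreover, $\E$ is reflexive, because $\N/\E=\F/\F^+$ is pure of codimension one.

Finally, $\E(1)|_H=\E(1)/\E$ is a subsheaf of $\F/\F^+$, so its slopes are at most $b$. As its degree is bounded, they are also bounded below. By Theorem~\ref{thmsheaves}(a), the splitting type of $\E$ on a general line in $H$ lies in $[-C,C]$. Hence $\E(C)$ is globally generated by Proposition~\ref{propbounded}, and we conclude by \eqref{eqdelta} and \eqref{eqsections}.
\end{proof}

It remains to obtain the polynomial dependence on $\lambda$.

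\begin{proof}[Proof of Theorem~\ref{thmuniform}]
Take $u_i$ as in Proposition~\ref{propsections}. Let $E$ be the space of sums $\sum p_i(\bar z)u_i$, where the $p_i$ have degree at most $J$ in each variable. For $u\in E$, the polynomial in \eqref{eqline} has degree at most $J+C_2$ on every line parallel to a coordinate axis, where $C_2\leq C$. Let $\Gamma=\{0,1,\dots,J+C_2\}^n$, and fix $J\leq C$ so large that
\[
\dim E=r(J+1)^n>(r-1)|\Gamma|.
\]
Applying \eqref{eqline} and Lagrange interpolation in one variable at a time gives
\begin{equation}\label{eqgrid}
\sup_{|z|\leq1}|u(z)|\leq\lambda^C\max_{\gamma\in\Gamma}|u(\gamma)|,\qquad u\in E.
\end{equation}
So $\sum_\Gamma|u(\gamma)|^2$ defines a Hermitian norm on $E$. The evaluation maps $T_\gamma:E\to\C^r$ satisfy $\sum T_\gamma^*T_\gamma=1$. Thus $T_\gamma T_\gamma^*\leq1$, and the sum of their traces is $\dim E\geq(r-1)|\Gamma|+1$. For some $\gamma$, all eigenvalues of $T_\gamma T_\gamma^*$ are therefore at least $1/|\Gamma|$.

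Hence there is a matrix $W$ with $W(\gamma)=I$, whose columns lie in $E$ and have norm at most $|\Gamma|^{1/2}$. It is controlled by \eqref{eqgrowth} and \eqref{eqgrid}, and Lemma~\ref{lmapair} finishes the proof.
\end{proof}

\section{Currents with prescribed annihilator ideals}\label{sectmain}

We first prove Theorem~\ref{thmmain} at the generic point of the parameter space. Theorem~\ref{thmuniform} gives pairs which are only measurable in $w$, and these cannot be multiplied by distributions. We use Bony's paraproduct, \cite{Bo}, instead of the product.

\begin{prop}\label{propgeneric}
Let $K=\C(w)$ and $T=\Sw'\otimes_{\C[w]}K$. If $M$ is a holonomic $A_n(K)$-module, then $\Ext^j_{A_n(K)}(M,T)=0$ for $j\geq1$, and $M$ embeds in some $T^q$.
\end{prop}

\begin{proof}
We begin by putting $M$ in general position. The group $Sp(2n,\C)$ acts on $A_n$, and each of its elements is induced by a $\C[w]$-linear automorphism of $\Sw'$. Indeed, generators are induced by linear changes of $z$, by multiplication by $e^{f-\bar f}$ with $f$ quadratic, and by the Fourier transformation with kernel $\exp(z\cdot z'-\overline{z\cdot z'})$.

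The support of the graded module of $M$ has dimension at most $n-1$ in $\P^{2n-1}$, on which the symplectic group acts transitively. A general translate thus misses $\{z=0\}$. Since the complex points of the group are Zariski dense, we may assume that the support itself does. Then $M$ is finite over $K[z]$. Having a connection, it is projective, and hence free by the Quillen--Suslin theorem.

So $M$ is given by a flat $L$ with entries in $K[z]$. By the Spencer resolution, $\Ext^j(M,T)$ is the cohomology of $\partial-L\wedge$ on $(j,0)$-forms in $z$ with coefficients in $T^r$. Let $g\in\C[w]$ be a common denominator of $L$, and put $D=g(\partial-L\wedge)$.

For $g(w)\neq0$, apply Theorem~\ref{thmuniform} with $\lambda(w)=2+c(1+|w|)^c/|g(w)|$, for a suitable $c$. The pairs satisfying its conclusion, with a fixed $q$, form a non-empty compact set in $C^\infty$, by \eqref{eqcauchy}. This set depends upper semicontinuously on $w$. By the Kuratowski--Ryll-Nardzewski selection theorem, we can choose $(U_w,V_w)$ to be Borel measurable. For large $k$, any prescribed finite number of $z$-derivatives of $g^kU$ and $g^kV$ have polynomial growth in $(z,w)$.

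The columns of $g^kU$ define a homomorphism $M\to T^q$. It is injective: if a row $p\in K[z]^r$ is in its kernel, then $p=pUV=0$ almost everywhere.

Now fix $j\geq1$. Given $s$, take $G$ from \eqref{eqhomotopy} on a sufficiently large space, and put $h_w=g^{2k}U_wGV_w$ with $k$ large. By \eqref{eqpair},
\begin{equation}\label{eqfibre}
D_wh_w+h_wD_w=\gamma(w),\qquad \gamma=g^{2k+1},
\end{equation}
on $(j,0)$-forms in $\Hs^{-s}$. Here $h_w$ is defined on these forms and on a fixed Hilbert space containing their images under all the $D_{w'}$. It takes values in some $\Hs^{-s'}$, and its norm has polynomial growth in $w$.

Choose $\psi\in\Sw(\C^m)$ whose Fourier transform is $1$ for $|\eta|\leq1$ and $0$ for $|\eta|\geq2$. Let $S_\nu$ be convolution in $w$ with $\psi_\nu=2^{2m\nu}\psi(2^\nu\cdot)$. Put $\Delta_0=S_0$ and $\Delta_\nu=S_\nu-S_{\nu-1}$ for $\nu\geq1$. We say that $v$ has \emph{class} $e$ if, for some $s$ and $c$,
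\[
\|\Delta_\nu v(w)\|_{-s}\leq c\,2^{e\nu}(1+|w|)^c\quad\text{for all }\nu\geq0.
\]
Every tempered distribution has some class. A series whose $\nu$th term satisfies this bound, and has spectrum in $2^{\nu-2}\leq|\eta|\leq2^{\nu+2}$ (in a ball if $\nu=0$), converges in $\Sw'$ to a distribution of class $e$.

Let $v$ be a $(j,0)$-form of class $e$ with $Dv=0$, and take $h$ for the corresponding $s$. Put
\[
h_\nu=S_{\nu-3}h,\qquad u=\sum_\nu h_\nu\Delta_\nu v.
\]
This is a series of the kind just described. Since $D$ and $\gamma$ are polynomial in $w$, the terms of
\[
Du-\gamma v=\sum_\nu\bigl((Dh_\nu+h_\nu D-\gamma)\Delta_\nu v-h_\nu[D,\Delta_\nu]v\bigr)
\]
satisfy the same spectral condition. By \eqref{eqfibre}, the operator $Dh_\nu+h_\nu D-\gamma$ at $w$ is the integral in $w'$ of
\[
\psi_{\nu-3}(w-w')\bigl((D_w-D_{w'})h_{w'}+h_{w'}(D_w-D_{w'})+\gamma(w')-\gamma(w)\bigr).
\]
Its norm is thus at most $2^{-\nu}$ times a polynomial in $|w|$. By Taylor's formula, $[D,\Delta_\nu]$ is a finite sum of $w$-derivatives of $D$ composed with convolutions, whose kernels are that of $\Delta_\nu$ multiplied by non-constant monomials. It gains a factor $2^{-\nu}$ as well. Hence $\gamma v-Du$ is a closed form of class $e-1$.

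After finitely many steps, a power of $g$ times $v$ is cohomologous to a closed form $v'$ of negative class. This is a continuous function of $w$, of polynomial growth, with values in some $\Hs^{-s}$. With a new choice of $h$, \eqref{eqfibre} gives $\gamma v'=D(hv')$. Since $g$ is invertible in $K$, the cohomology vanishes.
\end{proof}

Next we pass to the generic point of a subvariety. Let $\p\subset\C[w]$ be prime. Choose linear coordinates $w=(w',w'')$ such that $\C[w]/\p$ is a finite extension of $\C[w']$, and let $K\supseteq K'$ be the fraction fields. Put
\[
T_\p=\{u\in\Sw':\p u=0\}\otimes_{\C[w']}K',\qquad T'=\Sw'_{z,w'}\otimes_{\C[w']}K'.
\]

\begin{lma}\label{lmasupport}
As an $A_n(K)$-module, $T_\p$ is a non-empty direct sum of copies of $\Hom_{K'}(K,T')$.
\end{lma}

\begin{proof}
Choose $g\in\C[w']$ such that $Z=Z(\p)\setminus\{g=0\}$ is an unramified covering $\pi$ of $\{g\neq0\}$, with $\Ok(Z)$ free over $\C[w'][1/g]$. We use two standard facts, see \cite{AG}. First, inverting $g$ in $\Sw'$ gives the tempered distributions on the open set $\{g\neq0\}$. Second, those supported on $\C^n\times Z$ are uniquely finite sums $\sum\partial_{w''}^\alpha\dbar_{w''}^\beta i_*u_{\alpha\beta}$, where $i$ is the inclusion and the $u_{\alpha\beta}$ are tempered on $\C^n\times Z$.

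Locally, $\p$ is generated by functions $w''-\varphi(w')$ with $\varphi$ holomorphic. So such a sum is killed by $\p$ exactly when $u_{\alpha\beta}=0$ for all $\alpha\neq0$. The maps $\dbar_{w''}^\beta i_*$ are $\A$-linear. Finally, sending $u$ to the map $p\mapsto\pi_*(pu)$ identifies the tempered distributions on $\C^n\times Z$ with $\Hom_{\C[w'][1/g]}(\Ok(Z),\Sw'_{z,w'}[1/g])$. The inverse is given by $u=\sum p_i^\vee\pi^*\pi_*(p_iu)$, where $(p_i)$ and $(p_i^\vee)$ are dual bases for the trace form. Now tensor with $K'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
A maximal annihilator in $\C[w]$ of a non-zero element of $M$ is a prime $\p$, and the submodule killed by $\p$ is torsion-free over $\C[w]/\p$. Since $\A$ is Noetherian, $M$ has a finite filtration with quotients of this type. They are fibrewise holonomic by Lemma~\ref{lmaserre}.

We prove the vanishing by induction on the dimension of $\C[w]/\ann_{\C[w]}M$. We may assume that $M$ is torsion-free over $\C[w]/\p$, and we use the notation of Lemma~\ref{lmasupport}. By Theorem~\ref{thmmal}, $\Ext^i_\A(\A/\p\A,\Sw')=0$ for $i\geq1$. Change of rings and localization thus give
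\[
\Ext^j_\A(M,\Sw')\otimes_{\C[w']}K'=\Ext^j_{A_n(K)}(M\otimes K,T_\p).
\]
By Lemma~\ref{lmasupport} and adjunction, the right-hand side is a sum of copies of $\Ext^j_{A_n(K')}(M\otimes K,T')$. For $j\geq1$ this vanishes, by Lemma~\ref{lmaserre} and Proposition~\ref{propgeneric}. So each class in $\Ext^j_\A(M,\Sw')$ is killed by some non-zero $g\in\C[w']$. But multiplication by $g$ is injective on $M$, and $\Ext^j_\A(M/gM,\Sw')=0$ by induction. Hence $g$ is injective on $\Ext^j_\A(M,\Sw')$, which must then be zero.

We turn to the embedding. If $M$ is torsion-free over $\C[w]/\p$, Proposition~\ref{propgeneric} embeds $M\otimes K$ in $(T')^q$ over $A_n(K')$. By adjunction and Lemma~\ref{lmasupport}, it embeds in $T_\p^q$ over $A_n(K)$. Since $M$ is finitely presented, we may clear denominators to get an $\A$-linear map $M\to(\Sw')^q$. It is injective because $M\subseteq M\otimes K$.

In an exact sequence $0\to M'\to M\to M''\to0$, an embedding of $M'$ extends to $M$, since $\Ext^1_\A(M'',\Sw')=0$. Together with an embedding of $M''$, this extension embeds $M$. The filtration above thus gives the general case. For $M=\A/\mathcal J$, we let $R$ be the image of $1$.
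\end{proof}

\section{Non-holonomic systems}\label{sectnonhol}

The parameters $w$ can be taken to be the eigenvalues of commuting operators. This gives the following result, in which no parameters appear. The cases $P_i=z_i$ and $P_i=\partial_i$ are the classical theorems on division and on systems with constant coefficients.

\begin{thm}\label{thmintegrable}
Let $M$ be a finitely generated $A_n$-module with commuting endomorphisms $\theta_1,\dots,\theta_m$, such that $M/\sum(\theta_i-c_i)M$ is holonomic for every $c\in\C^m$. Then $\Ext^j_{A_n}(M,\Sw'(\C^n))=0$ for $j\geq1$.

In particular, let $P_1,\dots,P_n\in A_n$ be commuting operators of positive order whose principal symbols have a common zero set of dimension $n$. Here the order may be either the usual order or the total degree. Then $\Sw'(\C^n)$ is an injective module over $\C[P_1,\dots,P_n]$.
\end{thm}

\begin{proof}
Let $w_i$ act on $M$ as $\theta_i$, so that $M$ is fibrewise holonomic. Put $Y=\Sw'(\C^n)$. The $\dbar_w$-complex of $\Sw'$ is an $\A$-linear resolution of $Y[w]$ of length $m$. Theorem~\ref{thmmain} therefore gives $\Ext^i_\A(M,Y[w])=0$ for $i>m$.

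On the other hand, $M$ is resolved by the Koszul complex of $w-\theta$ on $\A\otimes_{A_n}M$, and
\[
\Ext^j_\A(\A\otimes_{A_n}M,Y[w])=\Ext^j_{A_n}(M,Y)[w].
\]
The Koszul cohomology of $w-\theta$ on this polynomial module is $\Ext^j_{A_n}(M,Y)$, placed in degree $m$. Hence $\Ext^j_{A_n}(M,Y)=\Ext^{j+m}_\A(M,Y[w])=0$ for $j\geq1$.

In the second statement, the symbols form a regular sequence, so $A_n$ is a free right module over the polynomial ring $\C[P]$. If $F$ is a finitely generated $\C[P]$-module, then $\Ext^j_{\C[P]}(F,Y)=\Ext^j_{A_n}(M,Y)$, where $M=A_n\otimes_{\C[P]}F$. The fibres of $M$ are finite sums of the holonomic modules $A_n/\sum A_n(P_i-c_i)$, so the first part applies.
\end{proof}

With at most two derivatives, no hypothesis on the system is needed.

\begin{thm}\label{thmtwo}
If $n\leq2$, then $\Sw'(\C^{n+m})$ is an injective $A_n[w]$-module for every $m$.
\end{thm}

\begin{proof}
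By Baer's criterion and the induction in the proof of Theorem~\ref{thmmain}, it suffices to prove the vanishing in Proposition~\ref{propgeneric} for every finitely generated $A_n(K)$-module $M$. After dividing by the largest holonomic submodule, we may assume that $M$ has no non-zero holonomic submodule. Its projective dimension is then at most $n-1\leq1$, see \cite{Bj}.

Finitely generated projective $A_n(K)$-modules are stably free. So $M$ has a free resolution of length one, given by a matrix $Q$ with independent rows. Taking a right inverse over the skew field of fractions and clearing denominators, we find a matrix $Q'$ with $QQ'=PI$, where $0\neq P\in A_n[w]$. By Lemma~\ref{lmascalar} on $\C^{n+m}$, the operator $P$ is surjective on $T$. Hence so is $Q$.
\end{proof}

It may seem simpler to look for currents which depend holomorphically on the parameters, as is done locally for regular systems in \cite{MS}. In the present setting they need not exist.

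\begin{ex}
Let $n=m=1$, and let $\mathcal J$ be generated by $\partial_z-w$. A tempered distribution $u$ which is holomorphic in $w$ is a polynomial in $w$. If $\partial_zu=wu$, comparison of the highest powers of $w$ gives $u=0$. On the other hand, $\mathcal J$ is the annihilator of the bounded function $e^{wz-\bar w\bar z}$.
\end{ex}

We do not know whether Theorem~\ref{thmtwo} holds for $n\geq3$. Our proof of Theorem~\ref{thmuniform} counts dimensions and uses Chern classes, so it needs the finite rank that comes from holonomicity of the fibres.

\begin{thebibliography}{Mal2}

\bibitem[AG]{AG} A. Aizenbud and D. Gourevitch, \emph{Schwartz functions on Nash manifolds}, Int. Math. Res. Not. (2008), Art. ID rnm155.

\bibitem[AW]{AW} M. Andersson and E. Wulcan, \emph{Residue currents with prescribed annihilator ideals}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{40} (2007), 985--1007.

\bibitem[Bj]{Bj} J.-E. Bj\"ork, \emph{Rings of differential operators}, North-Holland, 1979.

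\bibitem[BE]{BE} S. Bloch and H. Esnault, \emph{Algebraic Chern--Simons theory}, Amer. J. Math. \textbf{119} (1997), 903--952.

\bibitem[Bo]{Bo} J.-M. Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{14} (1981), 209--246.

\bibitem[CS]{CS} J. Cheeger and J. Simons, \emph{Differential characters and geometric invariants}, Lecture Notes in Math. 1167, Springer, 1985, 50--80.

\bibitem[DS]{DS} A. Dickenstein and C. Sessa, \emph{Canonical representatives in moderate cohomology}, Invent. Math. \textbf{80} (1985), 417--434.

\bibitem[H\"o]{Ho} L. H\"ormander, \emph{On the theory of general partial differential operators}, Acta Math. \textbf{94} (1955), 161--248.

\bibitem[HL]{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

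\bibitem[Ka]{Ka} M. Kashiwara, \emph{Regular holonomic $\mathcal D$-modules and distributions on complex manifolds}, Adv. Stud. Pure Math. \textbf{8} (1987), 199--206.

\bibitem[Lan]{Lan} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004), 251--276.

\bibitem[L\"ar]{Lar} R. L\"ark\"ang, \emph{Residue currents with prescribed annihilator ideals on singular varieties}, Math. Z. \textbf{279} (2015), 333--358.

\bibitem[Mal1]{Mal1} B. Malgrange, \emph{Ideals of differentiable functions}, Oxford Univ. Press, 1966.

\bibitem[Mal2]{Mal2} B. Malgrange, \emph{Filtration des modules holonomes}, in Analyse alg\'ebrique des perturbations singuli\`eres II, Hermann, 1994; and \emph{Connexions m\'eromorphes II: le r\'eseau canonique}, Invent. Math. \textbf{124} (1996), 367--387.

\bibitem[Mar]{Mar} M. Maruyama, \emph{On boundedness of families of torsion free sheaves}, J. Math. Kyoto Univ. \textbf{21} (1981), 673--701.

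\bibitem[Mo1]{Mo1} T. Mochizuki, \emph{The Stokes structure of a good meromorphic flat bundle}, J. Inst. Math. Jussieu \textbf{10} (2011), 675--712.

\bibitem[Mo2]{Mo2} T. Mochizuki, \emph{Algebraic integrable connections with bounded irregularity}, arXiv:2603.02750.

\bibitem[MS]{MS} T. Monteiro Fernandes and C. Sabbah, \emph{The relative Hermitian duality functor}, arXiv:2012.15171.

\bibitem[Pa]{Pa} M. Passare, \emph{Residues, currents, and their relation to ideals of holomorphic functions}, Math. Scand. \textbf{62} (1988), 75--152.

\bibitem[Sa1]{Sa1} C. Sabbah, \emph{\'Equations diff\'erentielles \`a points singuliers irr\'eguliers et ph\'enom\`ene de Stokes en dimension 2}, Ast\'erisque \textbf{263} (2000).

\bibitem[Sa2]{Sa2} C. Sabbah, \emph{Introduction to Stokes structures}, Lecture Notes in Math. 2060, Springer, 2013.

\end{thebibliography}

\end{document}
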